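\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{M}

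\begin{document}

\title[Rigidity of type III boundary factors]{Rigidity of type III factors from boundaries of $\tilde A_n$ buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field, let $v$ be a finite place of $k$, and let $\Om$ be the boundary of the building of $\PGL(n+1,k_v)$, where $n\ge2$. Then the factor $L^\infty(\Om)\rtimes\PGL(n+1,k)$ determines $n$, $k$ and $v$. Every isomorphism between two such factors preserves the Cartan subalgebra up to unitary conjugacy and is of algebraic origin. The same holds for $S$-arithmetic groups. In particular, the nonamenable type $\mathrm{III}_\lambda$ factors of Cutting and Robertson are pairwise nonisomorphic.
\end{abstract}

\maketitle

\section*{Introduction}

The action of a lattice on its boundary gives an amenable factor, and such a factor remembers very little. For the fundamental group of a closed negatively curved manifold it has type $\mathrm{III}_1$ \cite{Spa}. For a type rotating group acting simply transitively on the vertices of an $\tilde A_n$ building of order $q$, it has type $\mathrm{III}_\lambda$, with $\lambda=1/q$ for odd $n$ and $\lambda=1/q^2$ for even $n$. This is due to Ramagge and Robertson \cite{RR} when $n=2$ and $q\ge3$, and to Cutting and Robertson \cite{CR} in general. By Connes' theorem \cite{Con} the number $\lambda$ determines the factor. The group, the building and even the rank are lost.

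Cutting and Robertson also treat the action of $\PGL(n+1,\QQ)$ on the boundary of the building of $\PGL(n+1,\QQ_p)$. Its type is given by the same formula, with $q=p$ \cite[Theorem 2]{CR}. This action is not amenable, so Connes' theorem does not apply, and the type sees only $p$ and the parity of $n$. We show that in this case the factor remembers the whole action.

Let $k$ be a number field. For a finite place $w$, let $\fo_w$ be the valuation ring of the completion $k_w$. For a set $S$ of finite places, put
\[
\G_S=\{g\in\PGL(n+1,k):\ g\in\PGL(n+1,\fo_w)\text{ for all finite }w\notin S\}.
\]
Fix a finite place $v$ and any set $\Sigma$ of finite places containing $v$. Let $\Om$ be the boundary of the building of $\PGL(n+1,k_v)$, and define
\[
M(n,k,v,\Sigma)=L^\infty(\Om)\rtimes\G_\Sigma .
\]
If $\Sigma$ contains every finite place then $\G_\Sigma=\PGL(n+1,k)$. For $k=\QQ$ and $\Sigma=\{p\}$ the group is $\PGL(n+1,\ZZ[1/p])$.

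There are some evident isomorphisms. A measurable cocycle $c:\G_\Sigma\times\Om\to\TT$ defines an automorphism $\theta_c(u_ga)=u_g\,c(g,\cdot)\,a$. Let $\iota$ denote the inverse transpose. If $\tau:k\to\tilde k$ is a field isomorphism carrying $v$ to $\tilde v$ and $\Sigma$ to $\tilde\Sigma$, then $\sigma=\tau$ or $\sigma=\iota\tau$ conjugates the two actions. It therefore defines an isomorphism $\theta_\sigma$ of the crossed products.

\begin{main}\label{main}
Let $n,\tilde n\ge2$, and let $\theta:M(n,k,v,\Sigma)\to M(\tilde n,\tilde k,\tilde v,\tilde\Sigma)$ be an isomorphism. Then $n=\tilde n$, there is a field isomorphism $\tau:k\to\tilde k$ carrying $v$ to $\tilde v$ and $\Sigma$ to $\tilde\Sigma$, and
\[
\theta=\Ad u\circ\theta_\sigma\circ\theta_c
\]
for some unitary $u$, some $\sigma\in\{\tau,\iota\tau\}$ and some cocycle $c$.
\end{main}

No compatibility of $\theta$ with states or subalgebras is assumed. The theorem completes the classification of the factors in \cite[Theorem 2]{CR}.

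\begin{maincorollary}\label{cor}
The factors $L^\infty(\PGL(n+1,\QQ_p)/B)\rtimes\PGL(n+1,\QQ)$, where $n\ge1$, $p$ is prime and $B$ is a Borel subgroup, are pairwise nonisomorphic.
\end{maincorollary}

For fixed $n\ge 2$ and $p$, the factors $M(n,\QQ,p,\Sigma)$ all have the same type, by \cite[Proposition 3.3]{CR}. Theorem \ref{main} shows that they form a continuum of distinct factors. It also describes their symmetries.

\begin{main}\label{out}
For $n\ge2$ the factor $M=M(n,k,v,\Sigma)$ is full, and
\[
\Out(M)\cong H^1(\G_\Sigma\curvearrowright\Om,\TT)\rtimes\big(\Aut(k,v,\Sigma)\times\ZZ/2\ZZ\big),
\]
where $\Aut(k,v,\Sigma)$ is the finite group of automorphisms of $k$ preserving $v$ and $\Sigma$.
\end{main}

At the level of orbit relations, rigidity for actions of this kind is well established. See Thomas \cite{Th} and Coskey \cite{Cos} for $p$-adic Grassmannians, and Ioana \cite{Io2} for real homogeneous spaces. Our last step follows the same pattern and rests on Ioana's cocycle superrigidity theorem \cite{Io1}. The difficulty is to recover $L^\infty(\Om)$ from the factor. Houdayer and Vaes \cite{HV} proved uniqueness of the Cartan subalgebra for nonamenable nonsingular actions of hyperbolic groups, and Drimbe and Vaes \cite{DV} treated dense subgroups of rank one groups. These results use weak amenability, which fails in higher rank. The closest result in higher rank is that of Boutonnet, Ioana and Peterson \cite[Corollary 1.2]{BIP}, on the $\mathrm{II}_1$ factors of profinite actions of $\SL(d,\ZZ)$. Section \ref{cartan} adapts their boundary argument, which in turn builds on the weak compactness of Ozawa and Popa \cite{OP}.

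That argument needs an invariant measure to be absent from a boundary, and two things obstruct it here. The group may be unbounded at infinitely many places. Moreover, at the place $v$ the algebra already contains an equivariant copy of the boundary. Both obstructions are removed in Sections \ref{kazhdan} and \ref{compare}. We use property (T), in the manner of Popa \cite{Po}, to locate the subfactors $L(\G_S)$. We then show that an isomorphism essentially preserves a dense algebra built from them, and we analyse intermediate subalgebras. The proofs of the results above are completed in Section \ref{classification}.

We do not prove that $L^\infty(\Om)$ is the only Cartan subalgebra of $M$. Our comparison is between members of the family, and we do not treat fields of positive characteristic.

Background on buildings may be found in \cite[Section 1]{CR}, and on arithmetic groups in \cite{Mar,Zim}.

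\section{Preliminaries}

We allow $n\ge1$ in this section and the next. Write $G=\PGL(n+1,k_v)$, $K=\PGL(n+1,\fo_v)$, $\cG=\G_\Sigma$ and $\G=\G_\emptyset$. Let $K_j$, $j\ge1$, be the principal congruence subgroups of $K$. Let $G^+$ and $K^+$ be the images of $\SL(n+1,k_v)$ and $\SL(n+1,\fo_v)$; they are open in $G$.

\subsection{The boundary}
Let $\fX$ be the building of $G$ and $O$ the vertex fixed by $K$. The group $K^+$ is transitive on $\Om=G/B$. Let $\nu$ be the $K$-invariant probability measure on $\Om$.

For $\ell\in\ZZ_+^n$, let $\omega(\ell)$ be the vertex with coordinates $\ell$ in the sector $[O,\omega)$, and let $V_\ell$ be the finite set of all such vertices. The sets $\Om_x=\{\omega:\omega(\ell)=x\}$, for $x\in V_\ell$, partition $\Om$. A statement holds for \emph{deep} $\ell$ if it holds whenever all coordinates of $\ell$ are sufficiently large. For example, a locally constant function is constant on each $\Om_x$, $x\in V_\ell$, for deep $\ell$. The following facts are contained in \cite[1.1--1.6]{CR}.

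\begin{itemize}
\item[(B1)] There is a cocycle $b:G\times\Om\to\ZZ^n$, locally constant in $\omega$ and zero on $K\times\Om$, such that for each $g\in G$ and deep $\ell$,
\[
g\,\omega(\ell)=(g\omega)(\ell+b(g,\omega)),\qquad g\Om_x=\Om_{gx}\quad(\omega\in\Om,\ x\in V_\ell).
\]
\item[(B2)] If $gO=x$, then $g_*\nu$ is proportional to $\nu$ on $\Om_x$.
\end{itemize}

\subsection{Arithmetic groups}
We use the following standard facts. The last is a consequence of Furstenberg's lemma \cite[Section 3.2]{Zim}.

\begin{itemize}
\item[(A1)] For finite $S$, the group $\G_S$ is a finitely generated lattice in the product of the groups $\PGL(n+1,k_w)$, with $w$ archimedean or in $S$. It is commensurated by $\PGL(n+1,k)$, and it has property (T) if $n\ge2$.
\item[(A2)] The closure of $\G$ in $G$ contains $K^+$, and that of $\G_{\{v\}}$ contains $G^+$. A finite index subgroup of $\G$ is Zariski dense, and has open closure and trivial centralizer in $G$.
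\item[(A3)] A nontrivial element of $G$ has a null fixed point set in $G/Q$, for every proper parabolic subgroup $Q$.
\item[(A4)] An unbounded Zariski dense subgroup of $\PGL(n+1,k_w)$ preserves no probability measure on a Grassmannian of proper nonzero subspaces. A nonzero finite measure on $\Om$ which is absolutely continuous with respect to $\nu$ has compact stabilizer in $G$.
\end{itemize}

Call $S$ \emph{admissible} if it is a finite subset of $\Sigma\setminus\{v\}$. Then $\cG\cap K$ is the directed union of the groups $\G_S$ with $S$ admissible.

By (A2), the orbit $\cG O$ consists of the vertices whose types lie in some subgroup of $\ZZ/(n+1)\ZZ$. Hence there is a finite index subgroup $L\le\ZZ^n$ such that $b(\cG\times\Om)\subset L$, and $V_\ell\subset\cG O$ for $\ell\in L\cap\ZZ_+^n$. For each $x\in\cG O$ fix $g_x\in\cG$ with $g_xO=x$.

\subsection{The crossed product}
Put $A=L^\infty(\Om)$ and $M=A\rtimes\cG$, with $u_g^*au_g=a\circ g$. The action is essentially free and ergodic, so $A$ is a Cartan subalgebra of the factor $M$. Let $\phi=\nu\circ E_A$ and $\|y\|_\phi=\phi(y^*y)^{1/2}$.

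The standard bimodule decomposes as $L^2(M)=\bigoplus_gu_gL^2(A)$, and we call the summand indexed by $g$ the part of \emph{degree} $g$. Multiplication by $A$ on either side preserves degrees. Multiplication by $u_h$ translates them on the corresponding side. The \emph{support} of a vector is the set of degrees in which it is nonzero. The support of $y\in M$ is that of $y\phi^{1/2}$.

Let $A_j$ be the finite dimensional algebra of $K_j$-invariant functions. The union of the $A_j$ is the algebra of locally constant functions. For admissible $S$, put
\[
P=L(\G),\quad P_S=L(\G_S),\quad N_{S,j}=A_j\rtimes\G_S,\quad N_S=A\rtimes\G_S .
\]
These algebras lie in the centralizer of $\phi$, so they have $\phi$-preserving conditional expectations. Finally put
\[
s_x=1_{\Om_x}u_{g_x}\quad(x\in\cG O),\qquad\text{so that}\quad\sum_{x\in V_\ell}s_xs_x^*=1\quad(\ell\in L\cap\ZZ^n_+).
\]

\subsection{Intertwining}
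Let $N$ be a von Neumann subalgebra of the centralizer of $\phi$. The basic construction $\langle M,e_N\rangle$ has a trace with $\Tr(xe_Ny)=\phi(yx)$. As $M$-bimodules, $L^2(\langle M,e_N\rangle)\cong L^2(M)\otimes_NL^2(M)$.

For a von Neumann subalgebra $Q\subset M$, write $Q\preceq N$ if there are a nonzero row $r=(r_1,\dots,r_t)$ over $M$, which is a partial isometry, and a normal homomorphism $\pi:Q\to\Mat_t(N)$ with
\[
yr=r\pi(y)\qquad(y\in Q).
\]
If $Q'\cap M=\CC$ then $rr^*=1$, and we call $r$ an \emph{intertwiner} from $Q$ to $N$. We need two results of Popa, in the form given in \cite[Theorem 2.3 and its proof, Theorem 2.5]{HV}.

\begin{itemize}
\item[(I1)] If $L^2(\langle M,e_N\rangle)$ has a nonzero $Q$-central vector, then $L^2(M)$ contains a nonzero $Q$--$N$ bimodule of finite dimension over $N$. The existence of such a bimodule implies $Q\preceq N$.
\item[(I2)] Cartan subalgebras $\tilde A,A$ of a factor with $\tilde A\preceq A$ are unitarily conjugate.
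\end{itemize}

\begin{lemma}\label{escape}
Let $D\subset M$ be abelian, generated by an increasing sequence of finite dimensional algebras $D_j$. Let $\cP_j$ be the set of minimal projections of $D_j$. If $D\not\preceq A$, then for all $x,y\in M$,
\[
\sum_{d\in\cP_j}\|E_A(xdy)\|_\phi^2\to0 .
\]
\end{lemma}

\begin{proof}
The element $T_j=\sum_d d\,ye_Ay^*d$ is the orthogonal projection of $ye_Ay^*$ onto the $D_j$-central vectors of $L^2(\langle M,e_A\rangle)$. So $T_j$ converges to a $D$-central vector, which is zero by (I1). The sum in question is $\Tr(T_j\,x^*e_Ax)$.
\end{proof}

The next lemma is a case of the familiar passage to relative commutants.

\begin{lemma}\label{commutant}
Let $\tilde A$ be a Cartan subalgebra of $M$. Suppose that $D\subset A$ satisfies $D'\cap M=A$ and $D\preceq\tilde A$. Then $\tilde A\preceq A$.
\end{lemma}

\begin{proof}
Let $r$ be a row witnessing $D\preceq\tilde A$. An element $d\in\tilde A$ is central in $\Mat_t(\tilde A)$, so $rdr^*=\sum_ir_idr_i^*$ commutes with $D$ and lies in $A$.

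Take partitions $\cP_j$ for $\tilde A$ as in Lemma \ref{escape}. Since $\tilde A$ is maximal abelian, $\sum_dd\,r^*r\,d$ converges weakly to the matrix $h$ obtained by applying $E_{\tilde A}$ to the entries of $r^*r$. Hence
\[
\sum_{d\in\cP_j}\|E_A(rdr^*)\|_\phi^2=\sum_{d\in\cP_j}\phi(rd\,r^*r\,dr^*)\to\phi(rhr^*).
\]
The limit is positive: $rhr^*=0$ would give $hr^*r=0$, hence $h^2=0$ and $r=0$. Now apply Lemma \ref{escape}.
\end{proof}

\section{The measure preserving arithmetic subgroups}\label{kazhdan}

We begin with an averaging lemma. Related results for measure preserving compact actions appear in \cite{CD}.

\begin{lemma}\label{graded}
\begin{enumerate}
\item A closed $P$--$P$ subbimodule of $L^2(M)$ contains the homogeneous components of its elements.
\item So does a von Neumann algebra $\cN$ with $P\subset\cN\subset M$.
\item $P'\cap M=\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
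Fix $g\in\cG$, and let $\Delta$ have finite index in $\G\cap g^{-1}\G g$. Let $\Delta$ act on $L^2(M)$ by
\begin{equation}\label{twisted}
\eta\mapsto u_{g\gamma g^{-1}}\,\eta\,u_\gamma^* .
\end{equation}
This sends degree $gh$ to degree $g\gamma h\gamma^{-1}$. By (A2) the orbit of $gh$ is infinite unless $h=1$. So the invariant vectors are the elements of $u_gL^2(A)^\Delta$.

The projection of $\eta$ onto these vectors lies in the closed convex hull of its orbit. For $\Delta=\G\cap g^{-1}\G g\cap K_j$, these projections increase with $j$ to the projection onto degree $g$. This proves (1). It also proves (2), because convex combinations of the elements $u_{g\gamma g^{-1}}yu_\gamma^*$ have norm at most $\|y\|$. For (3), take $g=1$ and $\Delta=\G$, which is ergodic on $\Om$.
\end{proof}

Let $\cA$ be the linear span of the elements $u_g\,a\,z$, where $g\in\cG$, $a$ is locally constant, and $z\in P_S$ for some admissible $S$.

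\begin{lemma}\label{core}
The space $\cA$ is a $*$-algebra.
\begin{enumerate}
\item If $y\in\cA$, then for every sufficiently large admissible $S$ there are finitely many $y_j\in\cA$ with $P_S\,y\subset\sum_jy_jP_S$.
\item If $y\in M$ and $Py\subset\sum_jy_jP_S$, for some admissible $S$ and finitely many $y_j\in M$, then $y\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $u_ga$, let $\Delta$ be a finite index subgroup of $\G_S\cap g^{-1}\G_Sg$ which fixes $a$. Then $L(g\Delta g^{-1})\,u_ga=u_ga\,L(\Delta)$, and $g\Delta g^{-1}$ has finite index in $\G_S$. This gives (1), which implies that $\cA$ is a $*$-algebra.

For (2), let $\cK$ be the closed linear span of $PyP_S\phi^{1/2}$. It has finite dimension over $P_S$. By Lemma \ref{graded}, $\cK=\bigoplus_gu_gW_g$ with $W_g\subset L^2(A)$, and therefore
\[
\sum_{g\in\cG/\G_S}\dim W_g=\dim_{P_S}\cK<\infty .
\]
By (\ref{twisted}), $W_g$ is invariant under $\G\cap g^{-1}\G g$, and hence under a compact open subgroup of $G$. Being finite dimensional, it consists of locally constant functions.

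Let $g$ run over coset representatives and $a$ over an orthonormal basis of $W_g$. The finitely many elements $u_ga$ form an orthonormal basis of $\cK$ over $P_S$. Thus $y=\sum u_ga\,E_{P_S}(a^*u_g^*y)\in\cA$.
\end{proof}

The next result uses the amenability of the action of $G$ on $\Om$, in the explicit form provided by sectors.

\begin{proposition}\label{locate}
Let $\Lambda$ be a countable group of unitaries in $M$ with property (T), contained in the centralizer of a faithful normal state $\psi$. Suppose that $Q=\Lambda''$ satisfies $Q'\cap M=\CC$. Then there is an admissible $S$ such that, for each finite index subgroup $\Delta\le\G_S$, there is an intertwiner from $Q$ to $L(\Delta)$.
\end{proposition}

\begin{proof}
Let $F_m=L\cap[m,2m]^n$ for large $m$, and $Y_m=\bigcup_{\ell\in F_m}V_\ell$. Enumerate $\cG$. Choose an admissible $S_m$ such that $\G_{S_m}$ contains every element $g_x^{-1}gg_{x'}$ which lies in $K$, where $x,x'\in Y_m$ and $g$ is among the first $m$ elements of $\cG$. Let $E_m$ be the expectation onto $P_{S_m}$. Put $c_x=\nu(g_x^{-1}\Om_x)$ and $t_x=(|F_m|c_x)^{-1/4}s_x$, and define a normal completely positive map
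\[
\Phi_m(y)=\sum_{x,x'\in Y_m}t_x\,E_m(t_x^*yt_{x'})\,t_{x'}^* .
\]
It preserves degrees. If $y$ has degree $g$, only the terms with $x=gx'$ can survive, since otherwise $g_x^{-1}gg_{x'}\notin K$.

By (B2), the restriction of $\Phi_m$ to $A$ is the average, over $\ell\in F_m$, of the $\nu$-preserving expectations onto the partitions $\{\Om_x:x\in V_\ell\}$. So $\Phi_m$ is unital and preserves $\phi$.

Fix $g\in\cG$ and a locally constant $a$, and let $m$ be large. Suppose that $x'$ and $x=gx'$ lie in $Y_m$. Put $h=g_x^{-1}gg_{x'}\in\G_{S_m}$, and let $a(x')$ be the value of $a$ on $\Om_{x'}$. By (B1),
\begin{equation}\label{entry}
s_x^*\,u_ga\,s_{x'}=a(x')\,1_{g_x^{-1}\Om_x}\,u_h .
\end{equation}
Also $c_x=c_{x'}$, since $h$ preserves $\nu$. So this pair contributes $|F_m|^{-1}u_g\,a\,1_{\Om_{x'}}$ to $\Phi_m(u_ga)$. Summing gives $\Phi_m(u_ga)=u_ga\beta_m$, where
\[
\beta_m(\omega)=|F_m|^{-1}\,\big|\{\ell\in F_m:\ell+b(g,\omega)\in F_m\}\big|\to1
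\]
uniformly. The maps $\Phi_m$ are contractions for $\|\cdot\|_\phi$ and for the operator norm. It follows that $\Phi_m(y)\to y$ strongly for every $y\in M$.

Let $\xi=\psi^{1/2}$. In $\cH_m=L^2(M)\otimes_{P_{S_m}}L^2(M)$ consider the vector
\[
\zeta_m=\sum_{x\in Y_m}t_x\phi^{1/2}\otimes t_x^*\xi .
\]
For $y,z\in M$ we have $\langle y\zeta_mz,\zeta_m\rangle=\langle\Phi_m(y)\xi z,\xi\rangle$. So $\zeta_m$ is a unit vector, and for $u\in\Lambda$,
\[
\langle u\zeta_mu^*,\zeta_m\rangle=\langle\Phi_m(u)u^*\xi,\xi\rangle\to1 .
\]
By property (T), some $\cH_m$ has a nonzero $Q$-central vector. Take $S=S_m$. A module of finite dimension over $P_S$ has finite dimension over $L(\Delta)$, so (I1) completes the proof.
\end{proof}

\section{Comparison of two decompositions}\label{compare}

In this section and the next, $n,\tilde n\ge2$, and the two factors of Theorem \ref{main} are identified by means of $\theta$. Thus $M=A\rtimes\cG=\tilde A\rtimes\tilde\cG$. Objects attached to the second decomposition carry a tilde. Each statement has a mirror image, in which the two decompositions are exchanged.

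By (A1), Lemma \ref{graded} and Proposition \ref{locate}, each $P_S$ has an intertwiner to some $\tilde P_T$, and each $\tilde P_T$ has an intertwiner to some $P_S$.

\begin{lemma}\label{match}
If $r$ is an intertwiner from $P$ to $\tilde P_T$, then for all $i,l$,
\begin{equation}\label{cores}
r_i\,\tilde\cA\,r_l^*\subset\cA,\qquad r_i^*\,\cA\,r_l\subset\tilde\cA .
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in\tilde\cA$. Enlarge $T$ so that $\tilde P_Ty\subset\sum_jy_j\tilde P_T$, and let $z$ be an intertwiner from $\tilde P_T$ to some $P_S$. Then
\[
P\,r_iyz_m\subset\sum_{i',j,m'}r_{i'}y_jz_{m'}P_S .
\]
So $r_iyz_m\in\cA$ by Lemma \ref{core}. In the same way $r_lz_m\in\cA$. Since $zz^*=1$,
\[
r_iyr_l^*=\sum_m(r_iyz_m)(r_lz_m)^*\in\cA .
\]
This proves the first inclusion. Its mirror image, applied to $z$, gives $z_m\cA z_{m'}^*\subset\tilde\cA$. The second inclusion follows, because $r_i=\sum_m(r_iz_m)z_m^*$ and $r_iz_m\in\cA$.
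\end{proof}

An intertwiner need not give an inclusion of algebras, because $r^*r$ need not have entries in the target. We now correct this, at the cost of a finite index extension of the target.

\begin{proposition}\label{exact}
There are a row $r$ over $M$, with $rr^*=1$ and satisfying (\ref{cores}), an admissible set $T$ and an integer $j_0$, such that
\[
r^*Pr\subset\Mat_t(\tilde N_{T,j_0}).
\]
\end{proposition}

\begin{proof}
Start with an intertwiner $r$ from $P$ to some $\tilde P_T$, with homomorphism $\pi$. Put $e=r^*r$. By Lemma \ref{match}, $e\in\Mat_t(\tilde\cA)$. Let $C$ be the relative commutant of $\pi(P)$ in $\pi(1)\Mat_t(M)\pi(1)$. Then $e\in C$, and $e$ is a minimal projection of $C$ because $rCr^*\subset P'\cap M=\CC$.

The characters $\chi$ of $\ZZ^{\tilde n}$ form a torus, which acts on $M$ by
\[
\alpha_\chi(\tilde u_ga)=\tilde u_g\,\chi(\tilde b(g,\cdot))\,a .
\]
This action fixes every $\tilde P_T$ pointwise and preserves $\tilde\cA$. Each element of $\tilde\cA$ is a finite sum of eigenvectors. Hence the $\alpha_\chi(e)$ are minimal projections of $C$ which span a finite dimensional space.

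Finitely many minimal projections $e_i$ generate a finite dimensional algebra, since each $e_iCe_l$ has dimension at most one. So the $\alpha_\chi(e)$ generate an invariant finite dimensional $*$-algebra $C_0\subset C\cap\Mat_t(\tilde\cA)$. The torus is connected, so it preserves the simple summand of $C_0$ containing $e$. Its image in the automorphism group of that summand lies in a maximal torus, and so fixes a minimal projection $e_0$. Choose $c\in C_0$ with $cc^*=e$ and $c^*c=e_0$, and replace $r$ by $rc$. We may thus assume that $e$ is fixed by $\alpha$.

Averaging over the torus, we can now write each entry of $e$ as a finite sum of terms $\tilde u_g\,a\,z$, where $\tilde b(g,\cdot)=0$ on the support of $a$. After enlarging $T$, every entry of every element of $r^*Pr=e\pi(P)$ is a sum of such terms, with $z\in\tilde P_T$ and with $(g,a)$ in one fixed finite set.

Choose $\ell\in\tilde L$ deep, and let $x,x'\in\tilde V_\ell$. If $a$ does not vanish on $\tilde\Om_{x'}$, then $gx'\in\tilde V_\ell$ and $g\tilde\Om_{x'}=\tilde\Om_{gx'}$. Hence $\tilde s_x^*\,\tilde u_ga\,\tilde s_{x'}$ is zero unless $x=gx'$, and in that case it has the form (\ref{entry}) with $h\in\tilde\cG\cap\tilde K$. The same is true with $\tilde u_\gamma$, $\gamma\in\tilde\G_T$, in place of $\tilde u_ga$.

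All the elements $h$ that occur lie in a single group $\tilde\G_{T'}$, with $T'$ admissible. The finitely many characteristic functions that occur lie in a single $\tilde A_{j_0}$. Since $\sum_x\tilde s_x\tilde s_x^*=1$, it follows that $\tilde s_x^*\,\tilde u_ga\,z\,\tilde s_{x'}\in\tilde N_{T',j_0}$ for all $z\in\tilde P_T$. The row with entries $r_i\tilde s_x$, for $x\in\tilde V_\ell$, therefore has the required properties.
\end{proof}

\section{Conjugacy of the Cartan subalgebras}\label{cartan}

The following proposition is our version of the argument of \cite{BIP}. It uses the boundaries at the places other than $v$.

\begin{proposition}\label{boundary}
Let $D\subset\tilde A$ be a $\tilde K^+$-invariant von Neumann subalgebra. Suppose that there are a row $z$ over $M$ with $zz^*=1$, a finite set $F\subset\cG$ and an admissible $S$, such that all entries of all elements of $z^*Dz$ are supported in $F\G_S$. Then $D\preceq A$.
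\end{proposition}

\begin{proof}
Suppose not. Let $X$ be the product of the symmetric spaces and buildings of the groups $\PGL(n+1,k_w)$, with $w$ archimedean or in $S$. It is a proper CAT(0) space on which $\cG$ acts, and $\G_S$ acts properly. Let $\overline X=X\cup\partial X$ be the visual compactification, and fix $o\in X$.

A point of $\partial X$ determines a point at infinity in at least one factor, and hence a proper nonzero subspace of some $k_w^{n+1}$. By (A4), there is no $\G_S$-invariant probability measure on $\partial X$. We shall construct one.

The algebras $D_j=D\cap\tilde A_j$ generate $D$, as one sees by averaging over $\tilde K_j$. Let $\cP_j$ be the set of minimal projections of $D_j$, and let $\xi=\tilde\phi^{1/2}$, which commutes with $D$. For $x\in M$ define
\[
\eta_j(x)=(xd\xi)_{d\in\cP_j}\in L^2(M)^{\oplus\cP_j}.
\]
Then, for $c\in M$,
\begin{equation}\label{norms}
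\|\eta_j(x)\|=\|x\xi\|,\qquad\|\eta_j(x)c\|\le\|x\|\,\|\xi c\| .
\end{equation}
For a bounded function $f$ on $\cG$, let $m_f$ be the operator which multiplies the part of degree $g$ by $f(g)$.

\smallskip
\emph{Step 1. For each $R$, the part of $\eta_j(x)$ in the degrees $g$ with $d(o,go)\le R$ tends to zero.}

The part in any single degree tends to zero. This follows from Lemma \ref{escape}, on approximating $\xi$ by vectors $y\phi^{1/2}$. A set $F'\G_S$, with $F'$ finite, contains only finitely many $g$ with $d(o,go)\le R$. So it suffices to find, for each $\epsilon>0$, a finite $F'$ such that the part of $\eta_j(x)$ outside $F'\G_S$ has norm at most $2\epsilon$ for all $j$.

For any operator $m$, the number $\|m\eta_j(x)\|^2$ is the average of $\|mxy\xi\|^2$ over the unitaries $y=\sum_d\pm d$. Now $xy\xi=(xz)(z^*yz)(z^*\xi)$. Choose a row $x_0$ with finitely supported entries such that $\|(xz-x_0)z^*\xi\|<\epsilon$. Then choose a column $\xi_0$ of finitely supported vectors such that $\|x_0\|\,\|z^*\xi-\xi_0\|<\epsilon$. Since $y\xi=\xi y$, we obtain
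\[
\|xy\xi-x_0(z^*yz)\xi_0\|<2\epsilon .
\]
By hypothesis and (A1), $x_0(z^*yz)\xi_0$ is supported in a set $F'\G_S$ which is independent of $y$ and $j$. This proves Step 1.

\smallskip
Regard $f\in C(\overline X)$ as the function $g\mapsto f(go)$ on $\cG$. Fix a free ultrafilter and define sesquilinear forms on $M$ by
\[
\Psi_f(x,y)=\lim_j\,\langle m_f\eta_j(x),\eta_j(y)\rangle,\qquad\text{so that}\quad|\Psi_f(x,y)|\le\|f\|\,\|x\xi\|\,\|y\xi\| .
\]

\emph{Step 2. For every unitary $u\in M$,}
\[
\lim_j\,\langle m_f(\eta_j(x)u),\eta_j(y)u\rangle=\Psi_f(x,y).
\]

For fixed $h\in\cG$, the distance $d(gho,go)$ is independent of $g$. Hence $f(gho)-f(go)\to0$ as $d(o,go)\to\infty$. By Step 1 it follows that
\[
\|m_f(\eta_j(x)c)-(m_f\eta_j(x))c\|\to0
\]
for every finitely supported $c\in M$.

By Kaplansky's theorem, choose such a contraction $c$ with $\|\xi(u-c)\|$ and $\|\xi(1-cc^*)\|$ small. By (\ref{norms}), replacing $u$ by $c$ changes the left side by a small amount. The resulting limit equals $\lim_j\langle m_f\eta_j(x),\eta_j(y)cc^*\rangle$. By (\ref{norms}) again, this is close to $\Psi_f(x,y)$. This proves Step 2.

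\smallskip
\emph{Step 3. Construction of the measure.}

By the mirror image of Proposition \ref{locate}, there is an admissible $T$ and an intertwiner $r$, with homomorphism $\pi$, from $P_S$ to $L(\tilde\Delta)$, where $\tilde\Delta=\tilde\G_T\cap\tilde K^+$.

Let $u=\tilde u_\gamma$ with $\gamma\in\tilde\Delta$. Then $u$ commutes with $\xi$ and permutes $\cP_j$. So $\eta_j(xu)$ is obtained from $\eta_j(x)u$ by a permutation of coordinates which does not depend on $x$. Step 2 gives $\Psi_f(xu,yu)=\Psi_f(x,y)$. By linearity and continuity,
\begin{equation}\label{central}
\Psi_f(x,ya)=\Psi_f(xa^*,y)\qquad(a\in L(\tilde\Delta)).
\end{equation}

Define $\mu(f)=\sum_i\Psi_f(r_i,r_i)$. This is a positive measure on $\overline X$, of mass $\sum_i\|r_i\xi\|^2>0$. By Step 1 it is concentrated on $\partial X$. For $\gamma\in\G_S$ we have $m_{f\circ\gamma}=u_\gamma^*m_fu_\gamma$. Write $\pi(u_\gamma)=(a_{li})$, so that $u_\gamma r_i=\sum_lr_la_{li}$. By (\ref{central}),
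\[
\mu(f\circ\gamma)=\sum_{i,l,m}\Psi_f(r_la_{li},\,r_ma_{mi})=\sum_{l,m}\Psi_f\big(r_l\,\pi(1)_{lm},\,r_m\big)=\mu(f).
\]
So $\mu$ is $\G_S$-invariant, which is a contradiction.
\end{proof}

\begin{theorem}\label{conj}
The subalgebras $A$ and $\tilde A$ are unitarily conjugate.
\end{theorem}

\begin{proof}
By (I2) it suffices to show that $\tilde A\preceq A$. Take $r,T,j_0$ from Proposition \ref{exact}, and put $e=r^*r\in\Mat_t(\tilde N_{T,j_0})$. For $j\ge j_0$ define
\[
\cN_j=r\Mat_t(\tilde N_{T,j})r^*,\qquad\cN=r\Mat_t(\tilde N_T)r^*,\qquad D=\cN\cap A .
\]
The $\cN_j$ are von Neumann algebras containing $P$, and their increasing union is weakly dense in $\cN$. By (\ref{cores}), $\cN_j\subset\cA$. The algebra $D$ is invariant under $\G$, and hence under $K^+$.

\smallskip
\emph{Case 1: $D$ is infinite dimensional.}
The entries of $r^*Dr$ are supported in $\tilde\G_T$. So the mirror image of Proposition \ref{boundary} gives $D\preceq\tilde A$. By Lemma \ref{commutant} it remains to check that $D'\cap M=A$.

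We have $D=L^\infty(K^+/H)$, where $H$ is a closed subgroup of infinite index containing $K^+\cap B$. Let $p$ be the residue characteristic of $v$. The Lie algebra of $H$ is a proper $\QQ_p$-subalgebra of $\mathfrak{sl}(n+1,k_v)$ containing the Borel subalgebra. The root spaces are irreducible and pairwise inequivalent over $\QQ_p$ as modules for the diagonal subalgebra. So this Lie algebra is parabolic. Its normalizer is a proper parabolic subgroup $Q$ containing $H$. Therefore $D\supset L^\infty(G/Q)$, and (A3) gives $D'\cap M=A$.

\smallskip
\emph{Case 2: $D$ is finite dimensional.}
We first show that the support of $\cN$, meaning the union of the supports of its elements, is bounded in $G$.

The support of each $\cN_j$ is bounded. Otherwise, by Lemma \ref{graded}, $\cN_j$ would contain a norm convergent sum of homogeneous elements with unbounded support. This is impossible because $\cN_j\subset\cA$.

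Lemma \ref{graded} also shows that $E_A(\cN_j)=\cN_j\cap A$. These algebras increase to a dense subalgebra of $D$, so $D\subset\cN_j$ for large $j$. Fix a minimal projection $d\in D$, and for such $j$ let $H_j$ be the support of $d\cN_jd$. A homogeneous element $y\in d\cN_jd$ satisfies $y^*y,\,yy^*\in dDd=\CC d$, so it is a multiple of a unitary of $d\cN_jd$. Thus $H_j$ is a group.

Being bounded, $H_j$ fixes a point of $\fX$. It contains the stabilizer $\Delta$ of $d$ in $\G$, which has finite index in $\G$. The points of $\fX$ fixed by $\Delta$ form a bounded set, since otherwise $\Delta$ would fix a point at infinity, contrary to Zariski density. Therefore $\bigcup_jH_j$ is bounded. The group $\G$ is transitive on the minimal projections of $D$. Hence the support of $\cN$ lies in the bounded set $\G(\bigcup_jH_j)\G$.

By Lemma \ref{graded}(3), $\Mat_t(\tilde N_{T,j_0})$ is a $\mathrm{II}_1$ factor. So it contains finitely many elements $c_m$ with $\sum_mc_m^*ec_m=1$. Let $z_m$ be the first entry of the column $c_m^*r^*$. Then $zz^*=1$, so $\beta(y)=z^*yz$ is a normal homomorphism. Its entries are
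\[
z_m^*yz_{m'}=rc_m\,\mathrm{diag}(y,0,\dots,0)\,c_{m'}^*r^* .
\]
These lie in $\cN$ when $y\in\tilde A$, and in $\cA$ when $y\in\tilde\cA$.

Next, $\tilde A$ is contained in a von Neumann algebra generated by finitely many elements of $\tilde\cA$. Indeed, take a basis of $\tilde A_1$, together with the unitaries corresponding to a finite generating set of $\tilde\G_{\{\tilde v\}}$. By (A2), the translates of $\tilde A_1$ under this group record the base chamber of $[x,\omega)$ at every vertex $x$ of type $0$. They separate points, since any two boundary points lie in the boundary of a common apartment.

The images under $\beta$ of these finitely many generators have entries in $A\rtimes\G_{S\cup\{v\}}$, for some admissible $S$. So the same holds for $\beta(\tilde A)$. The entries of $\beta(\tilde A)$ are thus supported in a subset of $\G_{S\cup\{v\}}$ which is bounded in $G$. Such a subset lies in finitely many cosets of $\G_{S\cup\{v\}}\cap K=\G_S$. Proposition \ref{boundary}, applied to $\tilde A$, gives $\tilde A\preceq A$.
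\end{proof}

\section{Classification of the factors}\label{classification}

Identify a boundary point with its stabilizer. An isomorphism $\sigma:G\to\tilde G$ composed of a field isomorphism, an inner automorphism and possibly $\iota$ then induces a nonsingular homeomorphism $\sigma_*:\Om\to\tilde\Om$.

We use the following case of Ioana's theorem \cite[Theorem B]{Io1}. Let a group with property (T) have a free ergodic measure preserving action which is an inverse limit of actions on finite sets. Then every measurable cocycle into a countable group is cohomologous to one that factors through one of the finite sets.

\begin{proposition}\label{oe}
Let $n,\tilde n\ge2$, and let $\Theta:\Om\to\tilde\Om$ be a nonsingular orbit equivalence between the actions of $\cG$ and $\tilde\cG$. Then $n=\tilde n$, and there is a field isomorphism $\tau:k\to\tilde k$ carrying $(v,\Sigma)$ to $(\tilde v,\tilde\Sigma)$. Moreover, for some $\sigma\in\{\tau,\iota\tau\}$, we have $\Theta(\omega)\in\tilde\cG\,\sigma_*\omega$ almost everywhere.
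\end{proposition}

\begin{proof}
Apply Ioana's theorem to the action of $\G$ on $\Om=\varprojlim K_j\backslash\Om$ and the cocycle of $\Theta$. We obtain a $K_j$-orbit $U\subset\Om$, with stabilizer $\Delta$ in $\G$, a homomorphism $\delta:\Delta\to\tilde\cG$ and a measurable map $\Theta_1:U\to\tilde\Om$, such that almost everywhere
\[
\Theta_1(\omega)\in\tilde\cG\,\Theta(\omega),\qquad\Theta_1(\gamma\omega)=\delta(\gamma)\Theta_1(\omega)\quad(\gamma\in\Delta).
\]
The closure $\overline\Delta$ is open in $G$ and transitive on $U$. The measure $\mu=\Theta_{1*}(\nu|_U)$ is absolutely continuous and $\delta(\Delta)$-invariant. By (A4), the closure $H$ of the graph of $\delta$ in $\overline\Delta\times\tilde G$ is compact.

The group $H$ preserves the lift of $\nu|_U$ to the graph of $\Theta_1$. So if $(1,h)\in H$, then $h$ fixes $\mu$-almost every point, and $h=1$ by (A3). Thus $\delta$ extends continuously to $\overline\Delta$. After a change on a null set, $\Theta_1$ is equivariant for $\overline\Delta$.

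The Lie algebra of $G$ is simple over $\QQ_p$, so the kernel of $\delta$ is finite or open. It is not open, since $\mu$ has no atoms. Hence $v$ and $\tilde v$ have the same residue characteristic $p$, and $d\delta$ is an injective homomorphism of Lie algebras over $\QQ_p$. The same argument for $\Theta^{-1}$ shows that the two dimensions are equal. So $d\delta$ is an isomorphism.

This isomorphism is semilinear with respect to an isomorphism $\tau:k_v\to\tilde k_{\tilde v}$ of the centroids. By the description of the automorphisms of $\mathfrak{sl}(n+1)$ \cite[Chapters IX, X]{Jac}, we have $n=\tilde n$ and $d\delta=d\rho$, where $\rho=\Ad h\circ\sigma$, with $h\in\tilde G$ and $\sigma\in\{\tau,\iota\tau\}$. For $\omega\in U$, the Borel subalgebra fixing $\Theta_1(\omega)$ contains the image of the one fixing $\omega$. Therefore $\Theta_1=\rho_*$ on $U$.

Let $g\in\cG$ satisfy $gU\cap U\ne\emptyset$. For almost every $\omega\in U\cap g^{-1}U$,
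\[
\rho(g)\rho_*\omega=\rho_*(g\omega)\in\tilde\cG\,\Theta(g\omega)=\tilde\cG\,\rho_*\omega .
\]
Since $\tilde\cG$ is countable, (A3) gives $\rho(g)\in\tilde\cG$.

Such elements generate $\cG$. Indeed, $G^+$ is transitive on the dense open set of pairs of opposite flags. So by (A2), for any $g\in\cG$ there is $g_1\in\cG$ such that $g_1U$ meets both $U$ and $gU$, and we may write $g=g_1(g_1^{-1}g)$. Thus $\rho(\cG)\subset\tilde\cG$.

Conversely, let $g\in\tilde\cG$ satisfy $g\rho_*U\cap\rho_*U\ne\emptyset$. On a set of positive measure, the points $\omega$ and $\rho^{-1}(g)\omega$ have $\Theta$-images in the same orbit. Hence $\rho^{-1}(g)\in\cG$, and as before such elements generate $\tilde\cG$. So $\rho(\cG)=\tilde\cG$. Since $\cG U=\Om$, it follows that $\Theta(\omega)\in\tilde\cG\rho_*\omega$ almost everywhere.

We have $\tr\Ad\rho(g)=\tau(\tr\Ad g)$. For $g=(1+aE_{12})(1+E_{21})$, with $a$ a $\Sigma$-integer, $\tr\Ad g=(n+1+a)^2-1$. Hence the adjoint traces of $\cG$ generate the field $k$, and they are all integral at a finite place $w$ exactly when $w\notin\Sigma$. Therefore $\tau$ carries $(k,v,\Sigma)$ to $(\tilde k,\tilde v,\tilde\Sigma)$.

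It follows that $\sigma(\cG)=\tilde\cG$, so $h$ normalizes $\tilde\cG$. By Zariski density, $h\in\PGL(n+1,\tilde k)$. For a finite place $w\notin\tilde\Sigma$, the standard vertex is the only point of the building at $w$ fixed by $\tilde\cG$, so $h$ fixes it. Thus $h\in\tilde\cG$, and $\rho$ may be replaced by $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{conj} we may assume that $\theta(A)=\tilde A$. Then $\theta$ induces a nonsingular orbit equivalence $\Theta$ \cite{FM}. By Proposition \ref{oe}, $\Theta\sigma_*^{-1}$ belongs to the full group of $\tilde\cG$, so it is implemented by a unitary $u$ normalizing $\tilde A$. The automorphism $\theta_\sigma^{-1}\circ\Ad u^*\circ\theta$ fixes $A$ pointwise. It is therefore of the form $\theta_c$ \cite{FM}. \qed

\subsection{Proof of Corollary \ref{cor}}
Suppose that the factors for $(n,p)$ and $(\tilde n,\tilde p)$ are isomorphic. If $n,\tilde n\ge2$, apply Theorem \ref{main}. If $n=\tilde n=1$, the types are $\mathrm{III}_{1/p}$ and $\mathrm{III}_{1/\tilde p}$ by \cite[Theorem 2]{CR}, so $p=\tilde p$.

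Finally, suppose that $n\ge2$ and $\tilde n=1$. Proposition \ref{locate} embeds the $\mathrm{II}_1$ factor $P$, which has property (T), in a corner of a matrix algebra over some $L(\tilde\G_T)$. But $\tilde\G_T\subset\PGL(2,\QQ)$ has the Haagerup property \cite{GHW}. Such an embedding is impossible, by the argument of Connes and Jones \cite{CJ}. \qed

\subsection{Proof of Theorem \ref{out}}
Let $(y_m)$ be a bounded centralizing sequence in $M$. Then $\|u_\gamma y_mu_\gamma^*-y_m\|_\phi\to0$ for $\gamma\in\G$. The only vectors of $L^2(M)$ fixed under conjugation by $\G$ are the multiples of $\phi^{1/2}$, by the proof of Lemma \ref{graded}. Property (T) gives $\|y_m-\phi(y_m)\|_\phi\to0$, and similarly for $y_m^*$. So $M$ is full.

By Theorem \ref{main}, every outer class contains some $\theta_\sigma\theta_c$. Suppose that this automorphism is inner. The implementing unitary normalizes $A$, so $\sigma_*$ agrees with some $g\in\cG$ on a set of positive measure. Both maps are algebraic over $\QQ_p$, so they agree everywhere, and $\sigma=\Ad g$. As $n\ge2$, this forces $\sigma=\tau=\mathrm{id}$. The unitary then lies in $A$, and $c$ is a coboundary. Conversely, coboundaries give inner automorphisms. Since the $\theta_\sigma$ form a group which normalizes the group of all $\theta_c$, the result follows. \qed

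\end{document}
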